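\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}

\title[Stability of Riesz-type inequalities]{The optimal order of the stability constant in Riesz-type and isoperimetric inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine, up to an absolute factor, the best constant in the stability inequality for the ball as minimizer of the attractive functional $\int_E\int_E|x-y|^\beta$, for all dimensions $N\ge2$ and all $\beta>0$. We do the same for all Riesz potentials, all fractional perimeters and the classical perimeter. In particular, the squared Fraenkel asymmetry is at most $CN$ times the isoperimetric deficit, and the factor $N$ is optimal.
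\end{abstract}
\maketitle

\section{Introduction}
Many models with competing interactions are built from the shape functionals
\[
\fG_\beta(E)=\int_E\int_E|x-y|^\beta dxdy,\qquad V_\alpha(E)=\int_E\int_E\frac{dxdy}{|x-y|^{N-\alpha}},
\]
\[
P_s(E)=\frac{1-s}{\omega_{N-1}}\int_E\int_{\R^N\setminus E}\frac{dxdy}{|x-y|^{N+s}},
\]
where $\beta>0$, $\alpha\in(0,N)$ and $s\in(0,1)$. We write $P_1=P$ for the classical perimeter. Among sets of volume $\omega_N$, the unit ball $B$ minimizes $\fG_\beta$ and $P_s$ and maximizes $V_\alpha$. The distance of such a set from being a ball is measured by the asymmetry
\[
A(E)=\omega_N^{-1}\inf_{z\in\R^N}|E\Delta(B+z)|\in[0,2].
\]

Frank and Lieb \cite{FL} deduced from a theorem of Christ \cite{Ch} that
\begin{equation}\label{old}
\omega_NA(E)\le C(N,\beta)\sqrt{\fG_\beta(E)-\fG_\beta(B)},
\end{equation}
and Ascione \cite[Theorem 1.1]{As} proved \eqref{old} by a Fuglede-type expansion and mass transportation. The exponent is sharp, but neither proof identifies the size of $C(N,\beta)$. The second relies on concentration compactness, and the constants of the first are expected by its authors to be far from optimal. For $\beta\le2$, Yan and Yao \cite{YY} gave a constructive proof by comparison with the quadratic kernel. That comparison is not available for $\beta>2$.

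The analogue of \eqref{old} is known for $V_\alpha$ \cite{BC,FL,FP,YY}, for $P$ \cite{FMP} and for $P_s$ \cite{F5}. For $P$, the proof in \cite{FiMP} bounds $A(E)$ by the square root of the relative deficit times a constant of order $N^{8.5}$. Smaller powers are known for convex bodies (see \cite{KM}). To our knowledge, the correct dependence on $N$ was not known for $P$, $P_s$, $V_\alpha$, or $\fG_\beta$ with $\beta>2$.

Our first result gives the optimal order of $C(N,\beta)$ in both parameters.
\begin{thm}\label{T1}
There is an absolute constant $c>0$ such that, for all $N\ge2$, $\beta>0$ and measurable $E\subset\R^N$ with $|E|=\omega_N$,
\begin{equation}\label{main}
\fG_\beta(E)\ge\fG_\beta(B)\exp\Big(c\,\frac\beta N\,A(E)^2\Big).
\end{equation}
\end{thm}
Letting $\beta\to\infty$ gives $\operatorname{diam}E\ge2\exp(cA(E)^2/N)$, which improves the dependence on $N$ in the quantitative isodiametric inequality of \cite{MPP}. The second result covers the singular power kernels.
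\begin{thm}\label{T2}
There is an absolute constant $c>0$ such that, for all $N\ge2$, $\alpha\in(0,N)$, $s\in(0,1]$ and measurable $E\subset\R^N$ with $|E|=\omega_N$,
\[
1-\frac{V_\alpha(E)}{V_\alpha(B)}\ge c\,\frac{\alpha(N-\alpha)}{N^2}A(E)^2,\qquad
\frac{P_s(E)}{P_s(B)}-1\ge c\,\frac sN\,A(E)^2.
\]
\end{thm}
\begin{prop}\label{sharp}
There is an absolute constant $C$ such that each of these three inequalities, with $C$ in place of $c$, fails for every choice of the dimension and of the exponent.
\end{prop}
In particular, the least constant in \eqref{old} is comparable, within absolute factors, to $\omega_N\sqrt{N/(\beta\,\fG_\beta(B))}$. We do not determine the exact values of the best constants.

Four arguments are used, according to the exponent.
\begin{itemize}
\item For $2\le\beta\ll N$ we use a radial transport and Talagrand's inequality on the sphere. The case $\beta<2$ then follows by the comparison of Yan and Yao, whose method already suffices in that range.
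\item For $\beta\gtrsim N$ we show that the ball maximizes the mean width of each sublevel set of the potential, and we apply the Blaschke--Santal\'o inequality. The case $\beta=\infty$ of the first fact concerns intersections of balls (see \cite{PP}).
\item For mildly singular kernels we use positive definiteness.
\item For strongly singular kernels we use a nonlocal version of the identity of Fusco and Julin \cite{FJ} (see also the calibrations in \cite{Ca,HL}), together with subdivision along geodesics and a radial stretching.
\end{itemize}
In the last two cases we pass from local to global along a continuous rearrangement, as in \cite{Ch}. There we also split the perturbation at a height independent of $N$, an idea used for the Sobolev inequality in \cite{DEFFL}.

Section \ref{S2} collects preliminaries. Theorem \ref{T1} is proved in Section \ref{S3}, Theorem \ref{T2} in Section \ref{S4} and Proposition \ref{sharp} in Section \ref{S5}.

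\section{Preliminaries and notations}\label{S2}
From now on \emph{Lebesgue measure is divided by $\omega_N$}, so that $|B|=1$. The ratios in our theorems are unchanged. The letters $c,C$ denote absolute positive constants unless stated otherwise. Let $\sigma$ be the uniform probability on $S^{N-1}$. We use coordinates $v=|x|^N$ and $\omega=x/|x|$, so that $dx=dv\,d\sigma$. We set $B[w]=\{v<w\}$, while $B_r$ is the ball of radius $r$.

Riesz's inequality says that, at fixed volume, balls maximize $\int_E\int_Ej(|x-y|)$ when $j\ge0$ is nonincreasing and minimize it when $j\ge0$ is nondecreasing.

For independent uniform $\omega,\omega'\in S^{N-1}$, let $\theta=|\omega-\omega'|$ and let $\vartheta$ be their angle. The density of $\theta$ is $c_N\theta^{N-2}(1-\theta^2/4)^{(N-3)/2}$, with $c_N\le\sqrt N$. Let $\Pi_j$ be the projection onto spherical harmonics of degree $j$, and $L_j$ the corresponding zonal polynomial with $L_j(1)=1$. By the Funk--Hecke formula, a kernel $K(\omega\cdot\omega')$ has eigenvalues $\mu_j=\E[KL_j(\cos\vartheta)]$. For $K=\theta^b$ with $b>1-N$, writing $M(b)=\E\theta^b=\mu_0$, one has (see \cite{As,F5})
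\begin{equation}\label{eig}
M(b+2)=\frac{4(b+N-1)}{b+2N-2}M(b),\qquad \mu_{j+1}=\frac{j-b/2}{j+N-1+b/2}\,\mu_j.
\end{equation}
For $N\ge3$, Laplace's formula \cite{AH} reads $L_j(\cos\vartheta)=\E(\cos\vartheta+iZ\sin\vartheta)^j$, where $Z$ is a coordinate of a uniform point of $S^{N-2}$. Since $\E Z^2=1/(N-1)$, for $j\ge2$ it gives
\begin{equation}\label{lap}
1-L_j(\cos\vartheta)\ge\tfrac{N-2}{N-1}\sin^2\vartheta,\qquad
L_j(\cos\vartheta)\le\tfrac2{N-1}+\big(1-\tfrac12\sin^2\vartheta\big)^{j/2}.
\end{equation}
A harmonic $Y$ of degree $j$ satisfies $\|Y\|_4\le3^{j/2}\|Y\|_2$ \cite{Be}. By duality and H\"older's inequality,
\begin{equation}\label{hyp}
\|\Pi_jg\|_2\le3^{j/2}\|g\|_{4/3},\qquad\|Y\|_2\le3^j\|Y\|_1.
\end{equation}

For a compact convex set $K$ with support function $h_K$, put $\varpi(K)=\int h_K\,d\sigma$. Urysohn's inequality is $|K|\le\varpi(K)^N$. The Blaschke--Santal\'o inequality says that a suitable translate of a convex body satisfies $|K|\int h_K^{-N}d\sigma\le1$ (see \cite{Sc} for both).
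\begin{lem}\label{ury}
If $K$ is a convex body and $\varpi(K)^N=e^\varepsilon|K|$ with $\varepsilon\le1$, then, after a translation, $|K\setminus B[|K|]|\le C\sqrt\varepsilon\,|K|$.
\end{lem}
\begin{proof}
Scale so that $\varpi(K)=1$ and translate so that $\int h_K^{-N}d\sigma\le e^\varepsilon$. The function $g=N(h_K-1)$ has mean zero, and $h_K^{-N}\ge e^{-g}\ge1-g+g_-^2/2$. Hence $I=\int g_+d\sigma=\int g_-d\sigma$ satisfies $I^2\le2(e^\varepsilon-1)$. Urysohn's inequality for the convex hull of $K\cup B$ gives $|K\setminus B|\le(1+I/N)^N-1\le C\sqrt\varepsilon$. Finally, $|B\setminus B[|K|]|\le\varepsilon$ and $|K|\ge1/e$.
\end{proof}

\section{The stability of the ball for $\fG_\beta$}\label{S3}
By truncating and rescaling, it suffices to prove Theorem \ref{T1} for bounded $E$. When $\beta\le N$, inequality \eqref{main} is equivalent, up to the value of $c$, to
\begin{equation}\label{add}
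\fG_\beta(E)-\fG_\beta(B)\ge c\,\frac\beta N\,\fG_\beta(B)A(E)^2.
\end{equation}

\subsection{The \textit{small exponent} case}
We first show that the kernel is nearly of rank one.
\begin{lem}\label{ker}
Let $0\le b\le\delta N$ with $\delta\le1/2$. Put $K(x,y)=|x-y|^b$ and $W(x)=\int_BK(x,y)dy$. Then $W$ is radial and nondecreasing, and $\int_BK(x,y)\,y\,dy=W_1(x)x$ with $W_1$ radial and $|W_1|\le2\delta W$. Moreover, if $\int_Bg=0$, then
\[
\Big|\int_B\int_BK(x,y)g(x)g(y)\,dxdy\Big|\le C\sqrt\delta\int_BWg^2.
\]
\end{lem}
\begin{proof}
Let $\mu_j(r,r')$ be the eigenvalues of $K$ for $|x|=r$ and $|y|=r'$, and put $t=\cos\vartheta$. Since $|x-y|^2\ge\max(r,r')^2(1-t^2)$, we have $(1-t^2)|\partial_tK|\le b\min(r/r',r'/r)K$. For $j\ge1$, integrating by parts with the differential equation of $L_j$ gives
\[
j(j+N-2)\mu_j=\E[(1-t^2)L_j'\,\partial_tK].
\]
As $|L_j'|\le j(j+N-2)/(N-1)$, we obtain $|\mu_j|\le2\delta\min(r/r',r'/r)\mu_0$. This proves the bound on $W_1$. By Cauchy--Schwarz, it also bounds the contribution of all degrees $j\ge1$ by $2\delta\int Wg^2$. So we may assume that $g$ is radial.

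By subharmonicity, $\mu_0$ is nondecreasing in each variable, and so is $W$. By homogeneity, $(r')^b\mu_0(r,1)\le\mu_0(r,r')\le\mu_0(r,1)$. Hence
\[
W(r)\le\mu_0(r,1)\le2W(r),\qquad r^bW(1)\le W(r)\le W(1).
\]
The kernel $\mu_0(r,r')-(r')^b\mu_0(r,1)$ is nonnegative. Its integral in $y$ is at most $\delta W(x)$, and its integral in $x$ is at most $W(y)$. By Cauchy--Schwarz it contributes at most $\sqrt\delta\int Wg^2$. Since $\int g=0$, the remaining term is bounded by
\[
\int_B2W|g|\int_B(1-r^b)|g|\le2\Big(\int_BW\int_B\frac{(1-r^b)^2}{W}\Big)^{1/2}\int_BWg^2\le C\delta\int_BWg^2.\qedhere
\]
\end{proof}

\begin{prop}\label{small}
There is an absolute $\delta\in(0,1/2]$ such that \eqref{add} holds whenever $2\le\beta\le\delta N$.
\end{prop}
\begin{proof}
Place the barycenter of $E$ at the origin. Let $\rho(\omega)=\int_0^\infty\chi_E(v,\omega)dv$, let $\mu=\rho\sigma$, and put $H=\int\log\rho\,d\mu$. By Talagrand's inequality on the sphere \cite{OV}, there is a coupling $(\omega,\eta)$ of $\mu$ and $\sigma$ with $\E|\omega-\eta|^2\le2H/(N-2)$. Let $u$ be an independent uniform variable in $(0,1)$. Define $R=R(u,\omega)$ by requiring that $uR^N$ be the $u$-quantile of the density $\chi_E(\cdot,\omega)/\rho(\omega)$. Then $R^N\ge\rho$. The points
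\[
x=u^{1/N}\eta,\qquad x'=u^{1/N}R\,\omega
\]
are uniform in $B$ and in $E$ respectively, and $\xi=x'-x$ has mean zero. Write $\E_u$ for expectation given $u$, and put $S(u)=\E_u(|x'|^2-|x|^2)=u^{2/N}\E_u(R^2-1)$.

We claim that
\begin{equation}\label{tal}
\E_u|\xi|^2\le CS(u).
\end{equation}
First, $R^2-1\ge\frac2N\log R^N$ gives $\E_u(R^2-1)\ge2H/N$. Next, $\E_uR^{-N}\le1$ and $R^2-1+\frac2N(R^{-N}-1)\ge(R-1)^2$ give $\E_u(R-1)^2\le\E_u(R^2-1)$. The claim follows because
\[
|R\omega-\eta|^2=(R-1)^2+R|\omega-\eta|^2\le2(R-1)^2+2|\omega-\eta|^2.
\]

Take an independent copy $(y,y',\zeta)$ of $(x,x',\xi)$, and use the notation of Lemma \ref{ker} with $b=\beta-2$. By convexity of $t^{\beta/2}$,
\begin{align*}
\fG_\beta(E)-\fG_\beta(B)&\ge\tfrac\beta2\,\E\big[K(x,y)(|x'-y'|^2-|x-y|^2)\big]\\
&=\beta\big(\E[WS]-2\E[W_1\,x\cdot\xi]-\E[K\,\xi\cdot\zeta]\big).
\end{align*}
We have $2\E_u[x\cdot\xi]=S-\E_u|\xi|^2$. Apply Lemma \ref{ker} to the components of $\E[\xi|x]$ and use \eqref{tal}. The last two terms are then at most $C\sqrt\delta\,\E[WS]$ in absolute value. For small $\delta$ the deficit is therefore at least $\frac\beta2\E[WS]$.

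Let $\phi(\omega)$ be the fraction of the mass of the ray through $\omega$ that lies in $\{v>\rho(\omega)\}$. Then $A(E)\le\|\rho-1\|_1+2\int\phi\,d\mu$. For $u>1-\phi$ we have $uR^N\ge(u+\phi)\rho$, hence $R^N\ge(1+\phi)\rho$. Since $Wu^{2/N}$ is nondecreasing, Pinsker's inequality yields
\[
\E[WS]\ge\frac2N\,\E[Wu^{2/N}]\Big(H+\int\phi\log(1+\phi)\,d\mu\Big)\ge\frac cN\,\E[Wu^{2/N}]\,A(E)^2.
\]
Finally, $\E[Wu^{2/N}]\ge\frac12\E W\ge\frac18\fG_\beta(B)$.
\end{proof}

\subsection{The \textit{large exponent} case}
Let $\beta\ge2$ and $\nu=\beta/N$. For a bounded set $G$ of positive measure, the potential $\psi_G(x)=\int_G|x-y|^\beta dy$ is strictly convex. Let $\Psi(v,w)$ be the value of $\psi_{B[w]}$ on $\{|x|^N=v\}$. It is strictly increasing in $v$ and homogeneous of degree $1+\nu$. Moreover,
\begin{equation}\label{logder}
\frac\nu4\le\frac{v\,\partial_v\Psi}{\Psi}\le\nu\qquad\text{for }v\ge w/2.
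\end{equation}
To see this, take $w=1$, so that $|x|^2\ge1/2$. Jensen's inequality gives $\psi_B^{2/\beta}\ge|x|^2+\frac N{N+2}\ge\max(1,|x|^2)$. Now insert the bounds
\[
|x-y|^2-\tfrac12\le2x\cdot(x-y)\le2|x||x-y|
\]
in $x\cdot\nabla\psi_B=\beta\int_B|x-y|^{\beta-2}x\cdot(x-y)dy$ and use H\"older's inequality.

\begin{lem}\label{width}
If $|G|=w$ and $K=\{\psi_G\le t\}\neq\emptyset$, then $\Psi(\varpi(K)^N,w)\le t$. Consequently $|\{\psi_G\le t\}|\le|\{\psi_{B[w]}\le t\}|$ for every $t$.
\end{lem}
\begin{proof}
Let $T$ be the Brenier map from $B[w]$ to $G$. It is the gradient of a convex function whose Alexandrov Hessian has determinant one almost everywhere \cite{Vi}. Hence $\operatorname{div}T\ge N$ in the sense of distributions. Put $k(z)=|z|^\beta$ and $r=\varpi(K)$, and choose $x(\eta)\in K$ measurably with $x(\eta)\cdot\eta=h_K(\eta)$. By convexity,
\[
k(x(\eta)-Ty)\ge k(r\eta-y)+\nabla k(r\eta-y)\cdot\big[(x(\eta)-r\eta)-(Ty-y)\big].
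\]
Integrate over $\eta\in S^{N-1}$ and $y\in B[w]$. The left side is at most $t$, and the first term on the right gives $\Psi(r^N,w)$. The term containing $x(\eta)-r\eta$ is a multiple of $\int(h_K-r)d\sigma=0$. The last term equals $\int_{B[w]}\nabla g\cdot(Ty-y)dy$, where $g(y)=\int k(r\eta-y)d\sigma(\eta)$ is radial and nondecreasing. It is nonnegative, as one sees by testing $\operatorname{div}T-N\ge0$ with $g|_{\partial B[w]}-g$. The second assertion follows from Urysohn's inequality.
\end{proof}

\begin{prop}\label{large}
Inequality \eqref{main} holds for $\beta\ge\max(2,\delta N)$, with $\delta$ as in Proposition \ref{small}.
\end{prop}
\begin{proof}
Write $\fG_\beta(E)=e^{\nu\tau}\fG_\beta(B)$, $D=\fG_\beta(E)-\fG_\beta(B)$ and $A=A(E)$. We must show $A^2\le C\tau$, and we may assume that $\tau$ is below an absolute constant. Put $\ell=1/(2+\nu)$. Then $(1-\ell)^{1+\nu}\ge1/e$, and homogeneity gives $\fG_\beta(B)=2\ell\,\Psi(1,1)$.

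\emph{Step 1: a sublevel set of $\psi_E$ is close to a ball.} Let $F_u=\{\psi_E\le\lambda(u)\}$ be the sublevel set of measure $u$, and write $\varpi(F_u)^N=ue^{\varepsilon(u)}$. By Lemma \ref{width}, $\lambda(u)\ge\Psi(ue^{\varepsilon(u)},1)\ge\Psi(u,1)$. Since $\fG_\beta(E)=\int_E\psi_E\ge\int_{F_1}\psi_E$, we have
\begin{equation}\label{levels}
D\ge\int_0^1\big(\lambda(u)-\Psi(u,1)\big)du\ge\int_{1-\ell}^1\Psi(u,1)\big(e^{\nu\varepsilon(u)/4}-1\big)du,
\end{equation}
where we used \eqref{logder}. Again by \eqref{logder}, $\int_{1-\ell}^1\Psi(u,1)du\ge\fG_\beta(B)/(2e)$. So some $u\in[1-\ell,1]$ satisfies
\[
e^{\nu\varepsilon(u)/4}-1\le2e(e^{\nu\tau}-1)\le e^{2e\nu\tau}-1,
\]
that is, $\varepsilon(u)\le8e\tau$. Fix this $u$ and let $F=F_u$. By Lemma \ref{ury}, after translating $E$, we have $|F\cap B[u]|=(1-d)u$ with $d\le C\sqrt\tau$.

\emph{Step 2: the potential of $F$.} The first integrand in \eqref{levels} is nonnegative, so
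\[
\int_E\psi_F=\int_F\psi_E=\int_0^u\lambda\le D+\int_B\psi_{B[u]}.
\]
Apply the layer-cake formula to $\int_E\psi_F-\int_B\psi_{B[u]}$. By Lemma \ref{width}, the levels below $\Psi(1,u)$ contribute nonnegatively. Therefore
\begin{equation}\label{upper}
D\ge\int_1^\infty|E\setminus G_v|\,\partial_v\Psi(v,u)\,dv,\qquad G_v=\{\psi_F\le\Psi(v,u)\}.
\end{equation}
The set $G_v'=\{\psi_{F\cap B[u]}\le\Psi(v,u)\}$ contains both $G_v$ and $B$. Put $v'=v(1-d)^{-4(1+\nu)/\nu}$. By homogeneity and \eqref{logder},
\[
\Psi(v',(1-d)u)\ge(1-d)^{1+\nu}\Psi(v',u)\ge\Psi(v,u).
\]
Lemma \ref{width} then gives $|G_v'|\le v'$. Since $\nu\ge\delta$, for $1\le v\le1+A/4$ we obtain
\[
|E\setminus G_v|\ge|E\setminus B|-(v'-1)\ge A/4-C\sqrt\tau.
\]
Either $A\le8C\sqrt\tau$ and we are done, or $|E\setminus G_v|\ge A/8$ on this interval. In the second case we use \eqref{upper}, \eqref{logder} and $\Psi(1,u)\ge u^{1+\nu}\Psi(1,1)\ge\fG_\beta(B)/e$ to get
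\[
e^{\nu\tau}-1\ge\frac A{8e}\big(e^{\nu A/20}-1\big)\ge e^{\nu A^2/(160e)}-1.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Only $0<\beta<2$ remains, and here we follow \cite{YY}. Put $j(t)=\min(t^2,256)$ and $J(E)=\int_E\int_Ej(|x-y|)$. The function $t^\beta-\beta j(t)/512$ is nondecreasing, and $\fG_\beta(B)\le2$. By Riesz's inequality it therefore suffices to prove
\[
J(E)-\fG_2(B)\ge cA(E)^2/N.
\]
As $1\le\fG_2(B)\le2$, we may assume $J(E)<3$, and then, after a translation, $\int_Ej(|y|)dy<3$. Thus $|E\setminus B_3|\le1/3$ and $m=|E\setminus B_8|\le3/64$. Let $A'$ be the asymmetry of $E\cap B_8$ rescaled to unit volume, so that $A(E)\le A'+2m$. The case $\beta=2$ gives
\[
J(E)\ge\fG_2(E\cap B_8)+\tfrac{100}3m\ge(1-m)^3\fG_2(B)\Big(1+\frac{c(A')^2}N\Big)+\tfrac{100}3m.
\]
The right side is at least $\fG_2(B)+c(A')^2/N+27m$, for a smaller $c$. This concludes the proof.\qed

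\section{The Riesz potential and the fractional perimeter}\label{S4}
Let $k(z)=|z|^{-p}$, where $p=N-\alpha$ or $p=N+s$ with $s<1$. Put
\[
a=1-\frac pN,\qquad\kappa=M(2-p),\qquad\varphi(v)=\int_1^vw^{-p/N}dw.
\]
For $|E|=1$ let $f=\chi_E-\chi_B$ and
\[
D_r(E)=\int_B\int_B\chi_{B_r}(x-y)-\int_E\int_E\chi_{B_r}(x-y),\qquad\cD(E)=\int_0^\infty D_r(E)\,\frac{p\,dr}{r^{p+1}}.
\]
Then $\cD(E)$ is the deficit of $\int_E\int_Ek$ if $p<N$, and of $\int_E\int_{\R^N\setminus E}k$ if $p>N$. We may assume $\cD(E)<\infty$. If $p<N$ we may also assume, by approximation, that $E$ is bounded.

\subsection{An identity for the deficit}
For a radial kernel $j$, define the excess of a set $F$ and a radial function $g_j$ by
\[
\cX_j(F)=2\iint_{|x|>|y|}j(x-y)\chi_F(x)(1-\chi_F(y))\,dxdy,\qquad g_j(v)=2\int_{B[v]}j(x-y)dy,
\]
where $|x|^N=v$ in the second formula. If $j$ is bounded, and $j$ is integrable or $F$ is bounded, then
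\begin{equation}\label{id0}
\int_F\int_Fj=\int_Fg_j-\cX_j(F),\qquad g_j'(v)=\E\big[\theta^2j(v^{1/N}\theta)\big].
\end{equation}
The derivative is computed by keeping $x$ fixed and letting the ball grow through $x$. Its normal velocity at $\omega'$ is then $1-\omega\cdot\omega'=\theta^2/2$.

We use the subscript $r$ for $j=\chi_{B_r}$, and no subscript for $j=k$. The function $g_r$ increases from $0$ to $r^N$. By \eqref{id0} and Riesz's inequality, if $|F|=w$ then
\begin{equation}\label{Rr}
\cX_r(F)\ge\int|\chi_F-\chi_{B[w]}|\,|g_r-g_r(w)|.
\end{equation}
Since $\int_0^\infty g_r'(v)\,p\,r^{-p-1}dr=\kappa\varphi'(v)$, integration in $r$ gives
\begin{equation}\label{R}
\cX(F)\ge\kappa\int|\chi_F-\chi_{B[w]}|\,|\varphi-\varphi(w)|,\qquad\cD(E)=\cX(E)-\kappa\int|f||\varphi|.
\end{equation}
The last integral is finite under our assumptions. In the same way, the energy of $B$ equals $\kappa/(|a|(1+a))$ in both cases. Hence, for $s<1$, Theorem \ref{T2} is equivalent to
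\begin{equation}\label{goal}
\cD(E)\ge c\,\frac pN\,\kappa\,A(E)^2.
\end{equation}

\subsection{Reducing to a set close to the ball}
Given $0<\varepsilon<\gamma\le1/100$, put $\Sigma=(1-\gamma,1+\gamma)$ and $Q=\int|f|\min(|v-1|,\gamma)$. We call $E$ \emph{normalized} if
\[
\|f\|_1\le\varepsilon,\qquad\int_{\{v\in\Sigma\}}f\,v^{1-1/N}\omega\,dx=0.
\]
\begin{lem}\label{red}
If $\cD(E)\ge c_0\frac pN\kappa Q$ for all normalized sets, then \eqref{goal} holds with a constant depending only on $c_0$ and $\varepsilon$.
\end{lem}
\begin{proof}
Suppose first that $A(E)\le\varepsilon^2/9$. Let $g(x)$ be the point of $\overline\Sigma$ nearest to $|x|^N$, minus $1+\gamma$. The $C^1$ function $z\mapsto\int_Eg(x-z)dx$ attains its minimum, which we place at the origin. The vanishing of its gradient is the second condition above. By minimality, $Q=\int fg\le\gamma A(E)\le\gamma^2$. Since $\|f\|_1\le2t+Q/t$ for $t\le\gamma$, we get $A(E)\le\|f\|_1\le3\sqrt Q\le\varepsilon$. So $E$ is normalized, and \eqref{goal} follows.

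In general, a sequence of polarizations with respect to half-spaces containing the origin takes $E$ to $B$ in $L^1$ \cite{VS}. Polarization does not increase $D_r$ and preserves boundedness. Each step can be reached continuously in $L^1$ by moving its hyperplane in from infinity. Thus, if $A(E)>\varepsilon^2/9$, some $E'$ has $A(E')=\varepsilon^2/9$ and $\cD(E')\le\cD(E)$. Apply the first case to $E'$ and use $A(E)\le2$.
\end{proof}

For a normalized set, define the far parts
\[
E_+=E\cap\{v>1+\gamma\},\qquad E_-=\{v<1-\gamma\}\setminus E,\qquad m_\pm=|E_\pm|,
\]
and the near quantities
\[
U(\omega)=\int_\Sigma f\,dv,\qquad\bar U(\omega)=\int_\Sigma|f|\,dv,\qquad Q_0=\int_{\{v\in\Sigma\}}|f||v-1|.
\]
Then $Q=Q_0+\gamma(m_++m_-)$ and $\Pi_0U=m_--m_+$. The bathtub principle on each ray, and the centering condition together with $|v^{1-1/N}-1|\le\gamma$ on $\Sigma$, give
\begin{equation}\label{near}
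\|U\|_2^2\le2Q_0,\qquad\|\bar U\|_2^2\le4Q_0,\qquad\|\Pi_1U\|_2^2\le4\gamma^2Q_0.
\end{equation}

\subsection{The \textit{mildly singular} case}
\begin{prop}\label{mild}
For each $a_0\in(0,1)$ there are $\gamma,\varepsilon,c_0>0$, depending only on $a_0$, such that $\cD(E)\ge c_0\frac pN\kappa Q$ whenever $a\ge a_0$, $N\ge4/a_0$ and $E$ is normalized.
\end{prop}
\begin{proof}
Here $p\le N-4$. By \eqref{eig}, the eigenvalues $\mu_j$ of $\theta^{-p}$ are positive and decreasing, and
\[
\tfrac p{2N}\mu_0\le\mu_1\le\tfrac pN\mu_0,\quad\mu_2\le(1-\tfrac{a_0}2)\mu_1,\quad\kappa=2(\mu_0-\mu_1),\quad M(-p-2)\le N\mu_0.
\]
For a measure $\lambda$ write $\psi_\lambda=k*\lambda$ and $I(\lambda)=\int\psi_\lambda\,d\lambda$, and regard radial potentials as functions of $v$. Then
\begin{equation}\label{exp}
\cD(E)=2\int|f|\,|\psi_B-\psi_B(1)|-I(f).
\end{equation}
If $x,y$ have radii $r,r'$ and lie in $\{v\in\Sigma\}$, the formula $|x-y|^2=(r-r')^2+rr'\theta^2$ gives
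\begin{equation}\label{kerr}
|k(x-y)-\theta^{-p}|\le C\gamma\frac pN\Big(\theta^{-p}+\frac{\theta^{-p-2}}N\Big).
\end{equation}
The mean of the right side is at most $C\gamma\mu_1$. Also $\psi_{B[v]}(v)-\psi_B(1)=\kappa\varphi(v)/2$. Subtracting the potential of the shell between $B$ and $B[v]$, we find
\begin{equation}\label{slope}
\psi_B(1)-\psi_B(v)=(1+O(\gamma))\,\mu_1(v-1)\qquad(v\in\Sigma).
\end{equation}
Since $\psi_B$ is decreasing, for small $\gamma$ this yields
\[
\mathcal P:=\int_{E_+\cup E_-}|\psi_B-\psi_B(1)|\ge\tfrac12\gamma\mu_1(m_++m_-).
\]

Split $f=f_0+f_+-f_-$, where $f_\pm=\chi_{E_\pm}-m_\pm\sigma$ and $f_0=f\chi_{\{v\in\Sigma\}}-(\Pi_0U)\sigma$. By \eqref{kerr} and \eqref{near},
\[
I(f_0)\le\sum_{j\ge1}\mu_j\|\Pi_jU\|_2^2+C\gamma\mu_1Q_0\le(2-a_0+C\gamma)\mu_1Q_0.
\]
For the far parts, let $C'$ denote constants depending on $a_0$. We have $I(\chi_B)\le2\mu_0/(a(1+a))\le\mu_0+C'\mu_1$. Riesz's inequality and $1-m^{p/N}\le\frac pN\log\frac1m$ then give
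\[
I(\chi_{E_\pm})\le m_\pm^{1+a}I(\chi_B)\le\mu_0m_\pm^2+C'\mu_1m_\pm^{1+a_0/2}.
\]
By superharmonicity, $\psi_\sigma\ge\mu_0$ in $B$. Hence $\psi_B(1)=\int_B\psi_\sigma\ge\mu_0$ and, for $v\ge1$, $\psi_\sigma(v)=v^{-p/N}\psi_\sigma(1/v)\ge v^{-p/N}\mu_0$. Moreover, $|r\omega-y|^2\ge r|\omega-y|^2$ for $|y|\le1\le r$, so $\psi_B(v)\le v^{-p/2N}\psi_B(1)$ for $v\ge1$. It follows that $\mu_0-\psi_\sigma\le2(\psi_B(1)-\psi_B)$ outside $B$. Expanding $I(f_\pm)$, we conclude that
\[
I(f_+)+I(f_-)\le C'\mu_1\big(m_+^{1+a_0/2}+m_-^{1+a_0/2}\big)+4m_+\mathcal P\le C'\gamma^{-1}\varepsilon^{a_0/2}\mathcal P.
\]
Positive definiteness gives $I(f)\le(1+a_0/4)I(f_0)+C'(I(f_+)+I(f_-))$. Insert these bounds and \eqref{slope} in \eqref{exp}. Choosing $\gamma$ and then $\varepsilon$ small, we get $\cD(E)\ge\frac{a_0}4\mu_1Q_0+\mathcal P$. Since $\mu_1\ge p\kappa/(4N)$, the result follows.
\end{proof}

\subsection{The \textit{strongly singular} case}
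\begin{prop}\label{strong}
Let $\gamma=1/100$. There are absolute constants $a_0,\varepsilon,N_0>0$ such that $\cD(E)\ge\kappa Q/3$ whenever $a\le a_0$, $N\ge N_0$ and $E$ is normalized.
\end{prop}
The constants are chosen in the following order. First comes $v_*\le e^{-10}$, in Lemma \ref{deep}. Next comes $\vartheta_0\le1/10$, in Lemma \ref{holes}. Then $a_0$, and finally $\varepsilon$ and $1/N_0$, are taken as small as the lemmas below require.

For an interval $J$, let $\cX(J)$ be the part of $\cX(E)$ coming from pairs whose $v$-coordinates both lie in $J$, and similarly for $\cX_r(J)$. Split $\cX(E)=\cX_++\cX_-+\cX_0$, where
\[
\cX_+=\cX((1+\gamma,\infty)),\qquad\cX_-=\cX((0,\tfrac12))-\tfrac14\cX((v_*,\tfrac12)).
\]
In particular $\cX_0\ge\cX(\Sigma)$ and $\cX_0\ge\frac14\cX((v_*,1))$.

For $J\subset(v_*,1+\gamma)$ put $G(\omega)=\int_J(1-\chi_E)dv$ and
\[
\Theta(\omega,\omega')=\iint_{v>v',\ v,v'\in J}\chi_E(v,\omega)(1-\chi_E(v',\omega'))\,dvdv',\qquad n_J(\omega)=\Theta(\omega,\omega).
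\]
Expanding the products gives
\[
\Theta(\omega,\omega')+\Theta(\omega',\omega)=\tfrac12(G(\omega)-G(\omega'))^2+n_J(\omega)+n_J(\omega').
\]
Thus, if $\E_\vartheta$ is the average over pairs at angle $\vartheta$,
\begin{equation}\label{Gam}
\Gamma_J(\vartheta):=2\E_\vartheta\Theta=\sum_j(1-L_j(\cos\vartheta))\|\Pi_jG\|_2^2+2\int n_J\,d\sigma.
\end{equation}
The next lemma bounds the excess from below by this quadratic expression, with no regularity assumption on $E$.

\begin{lem}\label{sub}
$\cX(J)\ge0.95\,\kappa\inf_{\vartheta_0\le\vartheta\le2\vartheta_0}\Gamma_J(\vartheta)/\vartheta^2$.
\end{lem}
\begin{proof}
Let $\vartheta\le\vartheta_0$ and $n=\lceil\vartheta_0/\vartheta\rceil$, so that $n\vartheta\in[\vartheta_0,2\vartheta_0]$. Join $x_0=(v',\omega')$ to $x_n=(v,\omega)$, at angle $n\vartheta$, by points $x_i=(v_i,\omega_i)$ equally spaced in $v$ and along the geodesic. Then
\[
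\chi_E(x_n)(1-\chi_E(x_0))\le\sum_{i<n}\chi_E(x_{i+1})(1-\chi_E(x_i)).
\]
Each $(\omega_{i+1},\omega_i)$ is a uniform pair at angle $\vartheta$, and $(v,v')\mapsto(v_{i+1},v_i)$ has Jacobian $1/n$. Hence the part of $\Gamma_J(\vartheta)$ with $v-v'\le2/n$ is at least
\[
n^{-2}\Gamma_J(n\vartheta)\ge\theta^2\,\Gamma_J(n\vartheta)/(n\vartheta)^2.
\]
For such pairs $v-v'\le4\theta/\vartheta_0$, so that $|x-y|^2\le|x|^2\theta^2\big(1+16(Nv_*\vartheta_0)^{-2}\big)$. Therefore $k(x-y)\ge0.97\,\theta^{-p}$ for large $N$. It remains to average in $\vartheta$ and to note that, by \eqref{eig},
\[
\E[\theta^{2-p};\vartheta>\vartheta_0]\le4\vartheta_0^{-2}M(4-p)\le C\vartheta_0^{-2}(a_0+1/N)\kappa\le0.01\,\kappa.\qedhere
\]
\end{proof}

For $J=\Sigma$ we have $G=\gamma-U$ and $\|U\|_2^2+2\int n_\Sigma\,d\sigma=2Q_0$. Lemma \ref{sub}, \eqref{lap} and \eqref{near} then give
\begin{equation}\label{X0}
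\cX_0\ge0.92\,\kappa\big(2Q_0-\|\Pi_0U\|_2^2-\|\Pi_1U\|_2^2\big)\ge\kappa\big(1.8\,Q_0-(m_++m_-)^2\big).
\end{equation}
We now treat the far parts, starting with the outer one.

\begin{lem}\label{outer}
$\cX_++\frac1{10}\cX_0\ge\kappa\int_{E_+}(\varphi+\gamma)$.
\end{lem}
\begin{proof}
Inequality \eqref{R} for $B[1+\gamma]\cup E_+$, whose volume is at most $1+2\gamma$, gives
\begin{equation}\label{o1}
\cX_+\ge\kappa\int_{E_+}(\varphi-2\gamma).
\end{equation}
To recover the loss we apply \eqref{R} to a set of small volume. Put $q=N-p/2$ and $t=|x|^q$. In these coordinates
\[
k(x-y)\,dxdy=\frac{N^2}{q^2}\Big(4\sinh^2\frac{\log(t/t')}{2q}+\theta^2\Big)^{-p/2}dt\,dt'\,d\sigma\,d\sigma'.
\]
Let $t_1,t_2$ correspond to $v=1+\gamma/2$ and $v=1+\gamma$, and put $\ell=t_2/(t_2-t_1)\le C$. Define the radial map $\Phi(t)=\ell(t-t_1)$ on $(t_1,t_2]$ and $\Phi(t)=t$ for $t>t_2$. Let $F=\Phi(E\cap\{t>t_1\})$. Since $\Phi(t)/t$ is nondecreasing and $\Phi'\le\ell$, we have $\cX(F)\le\cX_++\ell^2\cX_0$. Since $\Phi(t)\le t$, also $|F|\le\ell\varepsilon$. As $E_+\subset F$, inequality \eqref{R} gives
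\begin{equation}\label{o2}
\cX_++\ell^2\cX_0\ge\kappa\int_{E_+}\big(\varphi+|\varphi(\ell\varepsilon)|\big).
\end{equation}
Now $|\varphi(\ell\varepsilon)|\ge(1-(\ell\varepsilon)^{a_0})/a_0\ge30\gamma\ell^2$ if $a_0$ and then $\varepsilon$ are small. Average \eqref{o1} and \eqref{o2}, with weight $1/(10\ell^2)$ on the latter.
\end{proof}

Let $E_*=E_-\cap B[v_*]$ be the set of deep holes.
\begin{lem}\label{deep}
If $v_*$ is small enough, then $\cX_-\ge\kappa\int_{E_*}(|\varphi|+1)-C\kappa|E_-\setminus E_*|$.
\end{lem}
\begin{proof}
We use $\chi_E(x)(1-\chi_E(y))\ge\chi_E(x)-\chi_E(y)$.

\emph{The case $p<N$.} We claim that $k*\sigma\ge\kappa$ in $B$. If $p\le N-2$, superharmonicity and \eqref{eig} give $k*\sigma\ge M(-p)\ge\kappa$, provided $a_0\le1/4$. If $p>N-2$, then $k*\sigma\ge1$ by subharmonicity, while $\kappa\le1$ because $|z|^{2-p}$ is superharmonic. So the mean of $k$ between the spheres at levels $v>v'$ is at least $\kappa v^{-p/N}$. Let $\phi(v)=\int(1-\chi_E(v,\omega))d\sigma$. Then
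\begin{align*}
\cX((0,\tfrac12))&\ge2\kappa\iint_{v'<v<1/2}v^{-p/N}(\phi(v')-\phi(v))_+\,dvdv'\\
&\ge2\kappa\int_0^{1/2}\phi\,\big(\varphi(\tfrac12)-\varphi-v^a\big)dv\ge2\kappa\int_0^{1/2}\phi\,(|\varphi|-2)\,dv.
\end{align*}
For $a_0\le1/100$ and $v\le v_*$ we have $|\varphi(v)|\ge8$. The lemma follows from $\cX_-\ge\frac34\cX((0,\frac12))$.

\emph{The case $p=N+s$.} Assume $\varepsilon\le v_*/2$. For every $r$, inequality \eqref{Rr} applied to $E\cap B[v_*]$ gives
\begin{equation}\label{d1}
\cX_r((0,v_*))\ge T_r:=\int_{E_*}\big(g_r(v_*/2)-g_r\big).
\end{equation}
We improve this for $r\le N^{-1/2}$. Let $\xi$ be uniform in $B$, so that $\E|\xi_1|\le N^{-1/2}$. We have
\[
H_r:=r^N-g_r(1)=r^N\,\mathbb P\big(|\xi_1|\le r|\xi|^2/2\big)\ge c\,r^{N+1}\sqrt N.
\]
For $w\in[\frac14,\frac12]$ put $b_w(y)=r^N\mathbb P(|y+r\xi|^N>w)$. Keeping only pairs in $B[w]$, we obtain
\[
\cX_r((0,\tfrac12))\ge2\int_{E_-\cap B[w]}\big(r^N-g_r-b_w\big).
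\]
Put $L=-\log(4v_*)$. If $y\in B[v_*]$ and $N$ is large, then $w^{2/N}-|y|^2-r^2\ge L/(4N)$. Markov's inequality gives $b_w(y)\le8r^{N+1}\sqrt N/L$, and we fix $v_*$ so small that this is at most $H_r/2$. For every $y\in B$,
\[
\int_{1/4}^{1/2}\chi_{B[w]}(y)\,b_w(y)\,dw\le r^N\frac N2\,\E\big(|y+r\xi|^2-|y|^2\big)_+\le CH_r.
\]
On $E_*$ we have $2(r^N-g_r)\ge2H_r+g_r(v_*/2)-g_r$, and elsewhere $r^N-g_r\ge0$. Averaging in $w$ therefore yields
\begin{equation}\label{d2}
\cX_r((0,\tfrac12))\ge T_r+H_r\big(|E_*|-C|E_-\setminus E_*|\big).
\end{equation}
The density of $\theta$ gives $\kappa\le CN^{s/2}/(1-s)$, whence
\[
\Lambda:=\int_0^{N^{-1/2}}H_r\,\frac{p\,dr}{r^{p+1}}\ge c\,\frac{N^{1+s/2}}{1-s}\ge cN\kappa.
\]
Thus $t:=\kappa(1+|\varphi(v_*/2)|)/\Lambda\le1/2$ for large $N$. For $r\le N^{-1/2}$, average \eqref{d1} and \eqref{d2} with weights $1-t$ and $t$. For larger $r$, use \eqref{d1} alone. Integrating in $r$ gives
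\[
(1-t)\cX((0,v_*))+t\,\cX((0,\tfrac12))\ge\kappa\int_{E_*}(|\varphi|+1)-C\kappa|E_-\setminus E_*|,
\]
and the left side is at most $\cX_-$.
\end{proof}

\begin{lem}\label{holes}
If $\vartheta_0$ is small enough, then $\cX_-+\frac1{10}\cX_0\ge\kappa\int_{E_-}(|\varphi|+1)$.
\end{lem}
\begin{proof}
Since $|\varphi|\le C$ on $(v_*,1)$, by Lemma \ref{deep} it suffices to prove $\cX_0\ge c\,\vartheta_0^{-2}\kappa|E_-\setminus E_*|$ with $c$ independent of $\vartheta_0$. Take $J=(v_*,1-\gamma/2)$ and $Z=(G-\gamma/8)_+$. On a ray with $G\le\gamma/4$, the set $E$ fills at least half of $(1-\gamma,1-\gamma/2)$. There $n_J$ is at least $\gamma/4$ times the $dv$-measure of $E_-\setminus E_*$ on the ray. On the other rays $Z\ge\gamma/8$. Hence
\[
|E_-\setminus E_*|\le C\Big(\|Z\|_2^2+\int n_J\,d\sigma\Big).
\]
By \eqref{lap}, there is $j_0=j_0(\vartheta_0)$ such that $L_j(\cos\vartheta)\le1/2$ for $j\ge j_0$ and $\vartheta\in[\vartheta_0,2\vartheta_0]$. Since $\sigma(Z>0)\le8\varepsilon/\gamma$, inequality \eqref{hyp} gives, for small $\varepsilon$,
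\[
\sum_{j<j_0}\|\Pi_jZ\|_2^2\le3^{j_0}(8\varepsilon/\gamma)^{1/2}\|Z\|_2^2\le\tfrac12\|Z\|_2^2.
\]
The sum in \eqref{Gam} equals $\frac12\E_\vartheta(G(\omega)-G(\omega'))^2$, so it does not increase when $G$ is replaced by $Z$. Thus $\Gamma_J(\vartheta)\ge\frac14\|Z\|_2^2+2\int n_J\,d\sigma$, and Lemma \ref{sub} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strong}]
On $\Sigma$ we have $|\varphi|\le1.1|v-1|$. By \eqref{R}, Lemmas \ref{outer} and \ref{holes}, and \eqref{X0},
\begin{align*}
\cD(E)&\ge\kappa\gamma(m_++m_-)+0.8\,\cX_0-1.1\,\kappa Q_0\\
&\ge\kappa\big(\gamma(m_++m_-)-(m_++m_-)^2+0.34\,Q_0\big).
\end{align*}
This is at least $\kappa Q/3$ when $\varepsilon\le\gamma/2$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Take $a_0$ and $N_0$ from Proposition \ref{strong}, with $N_0\ge4/a_0$. For $N\ge N_0$, inequality \eqref{goal} follows from Lemma \ref{red} and Propositions \ref{mild} and \ref{strong}.

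In the finitely many remaining dimensions we use two known results. Christ's theorem, in the form \cite[Theorem 1]{FL2}, gives $D_r(E)\ge c(N)A(E)^2$ for $r\in[\frac12,\frac32]$. Hence $\cD(E)\ge c(N)\,p\,A(E)^2$. This proves \eqref{goal} for $p\le N+\frac12$, where $\kappa\le C(N)$. For $s\in[\frac12,1)$, \cite[Theorem 1.1]{F5} gives $P_s(E)\ge P_s(B)(1+c(N)A(E)^2)$ with $c(N)$ independent of $s$.

Finally, the case $s=1$ follows by letting $s\to1$, since $P_s(E)\to P(E)$ for sets of finite perimeter and volume \cite{Da}.\qed

\section{The sharpness of the constants}\label{S5}
\begin{proof}[Proof of Proposition \ref{sharp}]
Let $Y(\omega)=\operatorname{Re}(\omega_1+i\omega_2)^j$ with $j\in\{2,3\}$, and let $E_t=\{v<1+tY(\omega)\}$ for small $t>0$. Then $|E_t|=1$. The symmetry group of $E_t$ has no nonzero fixed vector. So for each $z$ some symmetry $R$ satisfies $Rz\cdot z\le0$, and
\[
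|B\Delta(B+z)|\le|(B+Rz)\Delta(B+z)|\le2|E_t\Delta(B+z)|.
\]
By the triangle inequality and \eqref{hyp}, $A(E_t)\ge\frac13|E_t\Delta B|\ge3^{-4}t\|Y\|_2$. It therefore suffices to compute the limit, as $t\to0$, of the relative deficit divided by $t^2\|Y\|_2^2$.

For $\fG_\beta$ take $j=3$. By \eqref{id0} and dominated convergence, the deficit is $t^2\|Y\|_2^2(\mu_3-\mu_1)+o(t^2)$, where $\mu_j$ are the eigenvalues of $\theta^\beta$. From \eqref{id0} and \eqref{eig},
\[
\fG_\beta(B)=\frac{N^2M(\beta+2)}{(N+\beta)(2N+\beta)},\qquad\mu_3-\mu_1=\frac{\beta(N+2)M(\beta+2)}{(\beta+2N)(\beta+2N+2)}.
\]
The limit is thus $\frac{\beta(N+2)(N+\beta)}{N^2(\beta+2N+2)}\le\frac{2\beta}N$.

For the singular kernels take $j=2$. Since $(L_1-L_2)(\cos\vartheta)=\frac{\theta^2}{2(N-1)}\big(N+1-\frac N2\theta^2\big)$, formulas \eqref{R} and \eqref{eig} give
\[
\lim_{t\to0}\frac{\cD(E_t)}{t^2\|Y\|_2^2}=\E\big[\theta^{-p}(L_1-L_2)(\cos\vartheta)\big]=\frac{\kappa p}{2(2N-p)}.
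\]
Dividing by $\kappa/(|a|(1+a))$, we obtain $\frac{\alpha(N-\alpha)}{2N^2}$ for $V_\alpha$ and $\frac{s(N+s)}{2N^2}\le\frac sN$ for $P_s$. For $s=1$, the expansion of the area of a radial graph gives the same value $\frac{N+1}{2N^2}$.
\end{proof}

\end{document}
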